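# Isomorphic embeddings between noncommutative $L_p$-spaces for $p>2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $2<p<\infty$ we determine when one separable hyperfinite noncommutative $L_p$-space embeds isomorphically into another, with no complementation hypothesis. We show that a type III $L_p$-space never embeds into a semifinite one, and that a type II $L_p$-space never embeds into a type I one. For arbitrary von Neumann algebras and every $p\ne2$, we show that an isomorphic embedding induces an equivariant Markov operator between the flows of weights.

## 1. Introduction

Write $X\hookrightarrow Y$ if $X$ is linearly isomorphic to a subspace of $Y$. Let $R$ be the hyperfinite II$_1$ factor and $R_{0,1}=R\bar\otimes B(\ell_2)$. Let $S_p$ be the Schatten class, $K_p=(\bigoplus_n S_p^n)_p$, and $L_p=L_p(0,1)$.

Denote the flow of weights of a von Neumann algebra $M$ by $(Z_M,\theta)$. Write $M\preceq N$ if there is a normal unital positive map $Z_N\to Z_M$ commuting with $\theta$.

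### Previous results

* Haagerup, Rosenthal and Sukochev [HRS] showed that, for $1\le p<\infty$ and $p\ne2$, there are thirteen isomorphism classes of infinite-dimensional separable hyperfinite semifinite $L_p$-spaces. They determined the embeddings among them for $p<2$.
* Huang and Sukochev [HuS] proved that a type III $L_p$-space does not embed into a semifinite one when $0<p<2$. For $p>2$ they exclude *complemented* embeddings, by duality.
* Gao, Huang and Zhu [GHZ, Theorem 1.1] treated hyperfinite type III algebras $M,N$ with separable preduals, extending operator space results of Haagerup and Musat [HM]. For $1\le p<2$ they proved that $L_p(M)\hookrightarrow L_p(N)$ if and only if $M\preceq N$. They also proved that $M\preceq N$ gives a complemented embedding for every $1\le p<\infty$. This classifies these spaces up to isomorphism.
* For $p>2$ the classical non-embedding results are the following. The spaces $S_p^n$ do not embed uniformly into $L_p$ [Mc]; $L_p\not\hookrightarrow S_p$ [AL]; and $S_p\not\hookrightarrow L_p(R)$ [S].

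Duality turns an uncomplemented embedding into a quotient map, so the theorems for $p<2$ leave the embedding problem for $p>2$ open. We solve it for hyperfinite algebras and obtain obstructions for all algebras.

### New results

**Theorem A.** *Let $M,N$ be arbitrary nonzero von Neumann algebras, and let $0<p<\infty$, $p\neq2$. If $L_p(M)\hookrightarrow L_p(N)$, then $M\preceq N$.*

The main case is $p>2$, which is new even for hyperfinite factors. For $p<2$, the theorem removes hyperfiniteness and the restriction $p\ge1$ from the necessary condition in [GHZ].

**Theorem B.** *Let $2<p<\infty$.*

1. *If $L_p(M)\hookrightarrow L_p(N)$ and $N$ is semifinite, then $M$ is semifinite.*
2. *If $L_p(M)\hookrightarrow L_p(N)$ and $N$ is of type I, then $M$ is of type I.*
3. *If $N$ is of type I and $F$ has a faithful normal tracial state, then*
$$L_p(R_{0,1})\not\hookrightarrow L_p(N)\oplus L_p(F),\qquad L_p(S_p)\not\hookrightarrow S_p\oplus L_p(F).$$

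To state the classification, order eight basic spaces by the transitive closure of
$$\ell_p<K_p<S_p<L_p(S_p)<L_p(R_{0,1}),$$
$$\ell_p<L_p<L_p(K_p)<L_p(R)<L_p(R_{0,1}),$$
$$K_p<L_p(K_p)<L_p(S_p).$$
The thirteen classes of [HRS] are the direct sums over the thirteen nonempty downward closed sets of basic spaces. Let $\Delta_p(M)$ be the set corresponding to $L_p(M)$.

**Theorem C.** *Let $2<p<\infty$, and let $M,N$ be infinite-dimensional hyperfinite von Neumann algebras with separable preduals. The following are equivalent.*

1. *$L_p(M)\hookrightarrow L_p(N)$.*
2. *$L_p(M)$ is isomorphic to a complemented subspace of $L_p(N)$.*
3. *Either $N$ is not semifinite and $M\preceq N$, or both algebras are semifinite and $\Delta_p(M)\subset\Delta_p(N)$.*

The new implication is (1)$\Rightarrow$(3).

### Method

Raynaud and Xu [RX] split the limit of a bounded family in $L_p(N)$ into a part supported by the original space and a part disjoint from it. They detect these parts by comparing $\ell_2$-growth with $\ell_p$-growth. For $p>2$ this gives their Kadec–Pełczyński theorem: a Hilbertian subspace cannot escape from every fixed density.

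We apply this idea to spectral distributions on the flow of weights. Lemma 4.2 is the Kadec–Pełczyński statement, and Lemma 3.2 extracts the part of a limit that does not escape. We also use weak limits of square functions, as in the commutative work [JMST], and iterated Khintchine inequalities, as in [HP]. Averaging an embedding over finite-dimensional subalgebras also occurs in [GHZ].

## 2. Spectral functionals

Let $\widetilde N$ be the continuous core of $N$, with dual action $\theta$ and trace $\tau$ satisfying $\tau\circ\theta_s=e^{-s}\tau$. We use Haagerup's spaces $L_r(N)$, which consist of $\tau$-measurable operators, and the functional $\operatorname{tr}$ on $L_1(N)$; see [Te] or [RX, §1].

The algebra $Z_N$ is the centre of $\widetilde N$. The self-adjoint part $E_N$ of its predual is a real $L_1$-space. For $t>0$ and $f\in E_N$, put
$$U_tf=f\circ\theta_{\log t},\qquad D_t=tU_t .$$
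The $U_t$ form a strongly continuous group of lattice isometries. The relation $M\preceq N$ means that there is a *Markov operator* $E_M\to E_N$ commuting with all $U_t$. Here a Markov operator is a positive operator that preserves the norms of positive elements.

For $z\in Z_N^+$, the weight $\tau_z=\tau(z\,\cdot)$ is a trace. Following Haagerup and Størmer [HS], define $[y]\in E_N^+$ for $y\in L_r(N)$ by
$$[y](z)=\tau_z\big(1_{(1,\infty)}(|y|)\big).$$
The definition of $L_r(N)$ and the usual properties of distribution functions [FK] give
$$\|[y]\|=\|y\|_r^r,\qquad [t^{1/r}y]=D_t[y],\qquad [y]=[y^*]=[|y|^a]\quad(a>0),$$
$$[(y+y')/2]\le[y]+[y'],\qquad 0\le X\le X'\ \Rightarrow\ [X]\le[X'] .$$
Also, $[\,\cdot\,]$ is additive on positive elements with orthogonal supports. We identify $Z_{M_k(N)}$ with $Z_N$ and use the trace $\operatorname{Tr}\otimes\tau$, so $[y]\in E_N$ is defined for matrices as well.

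For $a,b\in L_1(N)_+$ we have
$$\|[a]-[b]\|\le\|a-b\|_1. \tag{2.1}$$
Indeed, $c=a+(b-a)_+$ dominates both $a$ and $b$, so the left side is at most $2\operatorname{tr}c-\operatorname{tr}a-\operatorname{tr}b=\|a-b\|_1$. By continuity of the Mazur map, $X\mapsto[X]$ is therefore continuous on every $L_r(N)_+$.

We need the following part of the Main Theorem of [HS].

**Haagerup–Størmer theorem.** *Let $M$ be of type III. If $a,b\in L_1(M)_+$ and $[a]=[b]$, then $\inf_u\|uau^*-b\|_1=0$, where $u$ runs over the unitaries of $M$. Moreover, every $f\in E_M^+$ satisfying $D_tf\ge f$ for all $t\ge1$ equals $[a]$ for some $a\in L_1(M)_+$.*

In the rest of this section, $1<q<\infty$. For $W\in L_q(N)_+$ put
$$\nu_W(z)=\tau_z\big((2W-1)_+\big).$$
Then $\nu_W=2\int_{1/2}^\infty[W/\lambda]\,d\lambda$, which belongs to $E_N^+$ because $q>1$.

**Lemma 2.1.** *If $W=W_1+\dots+W_m$ with $W_i\in L_q(N)_+$, then $\sum_i[W_i]\le\nu_W$.*

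*Proof.* Let $e_i=1_{(1,\infty)}(W_i)$ and $e=\bigvee_i e_i$. Then $\tau_z(e)\le\sum_i\tau_z(e_i)<\infty$ and $\tau_z(eW_ie)\ge\tau_z(e_i)$. Hence
$$\nu_W(z)\ge 2\tau_z(eWe)-\tau_z(e)\ge\sum_i\tau_z(e_i).\qquad\square$$

**Lemma 2.2.** *Let $\beta=\frac12\min(1/q,1-1/q)$. If $X,Y\in L_q(N)_+$ and $\|X\|_q^q,\|Y\|_q^q\le K$, then*
$$\operatorname{tr}(X^{q-1}Y)\le 2K^{1-\beta}\,\|[X]\wedge[Y]\|^\beta .$$

*Proof.* Put $a=X^q$, $b=Y^q$ and $\sigma=1/q$. Let $e$ be the support of $(a-b)_+$. By (2.1),
$$\delta:=\operatorname{tr}(a(1-e))+\operatorname{tr}(be)
=\tfrac12(\operatorname{tr}a+\operatorname{tr}b-\|a-b\|_1)\le\|[a]\wedge[b]\|\le K .$$
Hansen's inequality $eb^\sigma e\le(ebe)^\sigma$ (see [RX, Appendix]) and Hölder's inequality give
$$\|eb^\sigma\|_{1/\sigma}\le\|eb^\sigma e\|_{1/\sigma}^{1/2}\,\|b^{\sigma/2}\|_{2/\sigma}\le(\delta K)^{\sigma/2}.$$
In the same way, $\|a^{1-\sigma}(1-e)\|_{1/(1-\sigma)}\le(\delta K)^{(1-\sigma)/2}$. Inserting $1=e+(1-e)$ between the two factors, we obtain
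$$\operatorname{tr}(a^{1-\sigma}b^\sigma)\le K(\delta/K)^{\sigma/2}+K(\delta/K)^{(1-\sigma)/2}\le2K(\delta/K)^\beta.\qquad\square$$

## 3. Weighted Bratteli diagrams

A *diagram* $B$ has finitely many vertices at each level $n\ge0$, a single vertex $o$ at level $0$, and finitely many edges from each level to the next. Every vertex other than $o$ receives an edge. Each edge $e$ has a weight $t_e>0$, and the weights of the edges leaving any vertex sum to $1$.

For a path $i$, let $v(i)$ be its endpoint and $t_i$ the product of its weights. Paths start at $o$ unless stated otherwise.

Let $A_n$ be the finite-dimensional algebra with matrix units $e_{ij}$, where $|i|=|j|=n$ and $v(i)=v(j)$. Embed it in $A_{n+1}$ by $e_{ij}=\sum_e e_{ie,je}$. Let $A=A(B)$ be the weak closure of $\bigcup A_n$ in the GNS representation of the state $\varphi(e_{ij})=\delta_{ij}t_i$. This state is faithful on $A$, and its modular group multiplies $e_{ij}$ by imaginary powers of $t_i/t_j$; see [CW, Re].

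Let $d\in L_1(A)$ be the density of $\varphi$, and put
$$h=d^{1/p},\qquad x_{ij}=t_i^{-1/p}he_{ij}=t_j^{-1/p}e_{ij}h .$$
Then $\|x_{jj}\|_p=1$ and $x_{ij}^*x_{i'j}=\delta_{ii'}x_{jj}^2$. Consequently
$$h=\sum_{|i|=n}t_i^{1/p}x_{ii},\qquad
\Big\|\sum_{v(i)=v(j)} a_ix_{ij}\Big\|_p=\Big(\sum_i|a_i|^2\Big)^{1/2}. \tag{3.1}$$

A *$B$-system* in $E_N$ is a bounded family $(g_v)$ in $E_N^+$, indexed by the vertices, such that
$$g_v=\sum_{e\text{ leaving }v}D_{t_e}g_{v(e)} . \tag{3.2}$$
It is *nonzero* if $g_o\ne0$, and *normalized* if $\|g_v\|=1$ for all $v$.

The first lemma uses the Haagerup–Størmer theorem in the manner of [HM, §3]; compare also [GHZ, §3].

**Lemma 3.1.** *If $M$ is of type III and $E_M$ contains a normalized $B$-system, then $L_p(A(B))$ embeds isometrically into $L_p(M)$ for every $0<p<\infty$.*

*Proof.* Applying the Markov operator $\int_0^1D_t\,dt/t$, we may assume that $D_tg_v\ge g_v$ for $t\ge1$. Choose $a_v\in L_1(M)_+$ with $[a_v]=g_v$.

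For a vertex $v$ at level $n$, choose isometries $S_e\in M$, indexed by the edges leaving $v$, with $\sum_e S_eS_e^*=1$. By (3.2), the element $\sum_et_eS_ea_{v(e)}S_e^*$ has spectral functional $g_v$. After multiplying these isometries on the left by a common unitary, we have
$$\Big\|a_v-\sum_et_eS_ea_{v(e)}S_e^*\Big\|_1<2^{-n}.$$

For a path $i=e_1\cdots e_n$, put $S_i=S_{e_1}\cdots S_{e_n}$. Then $\pi(e_{ij})=S_iS_j^*$ defines a unital $*$-homomorphism on $\bigcup A_n$. The elements $\sum_{|i|=n}t_iS_ia_{v(i)}S_i^*$ form a Cauchy sequence in $L_1(M)_+$. Its limit $a$ satisfies
$$a\,\pi(e_{ij})=(t_i/t_j)\,\pi(e_{ij})\,a,\qquad \operatorname{tr}(a\pi(e_{ij}))=\varphi(e_{ij}),$$
because all terms with $n\ge|i|$ do.

The first identity shows that the support $s$ of $a$ commutes with the range of $\pi$. The state $\psi=\operatorname{tr}(a\,\cdot)$ is faithful on $sMs$, so the second identity shows that $s\pi$ extends to a normal embedding of $A$ into $sMs$. By the first identity, its range is invariant under the modular group of $\psi$. Takesaki's theorem gives a faithful normal conditional expectation onto this range. Hence $L_p(A)\subset L_p(sMs)\subset L_p(M)$ isometrically. $\square$

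Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. For a bounded sequence $(f_n)$ in $E_N$, let $\operatorname{nlim}f_n$ be the normal part of its weak$^*$ limit along $\mathcal U$ in $Z_N^*$. This operation is linear, positive and contractive. It commutes with every $D_t$ and extends the norm limit.

**Lemma 3.2.** *Let $(\gamma_v)$ be a bounded family in $E_N^+$, and put $\Gamma_n=\sum_{|i|=n}D_{t_i}\gamma_{v(i)}$. If $\inf_n\|\nu\wedge\Gamma_n\|>0$ for some $\nu\in E_N^+$, then $E_N$ contains a nonzero $B$-system.*

*Proof.* Put
$$g_v=\operatorname{nlim}_n\sum_kD_{t_k}\gamma_{v(k)},$$
where $k$ runs over the paths from $v$ to level $n$. This family is bounded and satisfies (3.2). The weak$^*$ limit of $\nu\wedge\Gamma_n$ is nonzero, as we see by evaluating at $1$. It is normal because it is dominated by $\nu$. It is therefore dominated by $g_o=\operatorname{nlim}\Gamma_n$. $\square$

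The next lemma encodes an arbitrary flow in a diagram. It is the reason that Theorem A needs no hyperfiniteness assumption.

**Lemma 3.3.** *For every $M\ne0$ there is a diagram $B$ with the following two properties.*

1. *$E_M$ contains a normalized $B$-system.*
2. *If $E_N$ contains a nonzero $B$-system, then there is a nonzero bounded positive operator $E_M\to E_N$ commuting with all $U_t$.*

*Proof.* We construct $B$, with rational weights, together with a normalized system $(f_v)$. Start with any positive $f_o$ of norm one.

Suppose the construction has reached level $n$, and let $\delta=2^{-n}$. The multiplicative group $\mathbb Q_{>0}$ is amenable. Choose a finite nonempty subset $F_n$ such that $|tF_n\triangle F_n|\le\delta|F_n|$ for the first $n$ positive rationals $t$ in a fixed enumeration, and for all $t=t_i$ with $|i|=n$.

Consider the finitely many elements $|F_n|^{-1}U_s^{-1}f_v$, where $s\in F_n$ and $v$ is at level $n$. Approximate from below, by simple functions, their densities with respect to their sum. This gives finitely many disjoint positive norm-one elements $b_w\in E_M$, a small rational $\rho>0$, and integers $m_{vsw}\ge0$, such that
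$$r_{vs}:=|F_n|^{-1}U_s^{-1}f_v-\sum_wm_{vsw}\,\rho s\,b_w\ \ge0,\qquad\|r_{vs}\|\le\delta/|F_n| . \tag{3.3}$$

Discard the unused indices $w$. Make the others vertices at level $n+1$, with $f_w=U_\rho^{-1}b_w$. For each $s$, join $v$ to $w$ by $m_{vsw}$ edges of weight $\rho s$. Call these edges *regular*.

The regular edges leaving $v$ contribute $f_v-r_v$ to (3.2), where $r_v=\sum_sU_sr_{vs}$. The number $\|r_v\|\le\delta$ is rational, since it is $1$ minus the sum of their weights. If $r_v\neq0$, add one edge of weight $\|r_v\|$ from $v$ to a new vertex carrying $D_{\|r_v\|}^{-1}r_v$. This completes the induction and proves (1).

Now let $(g_v)$ be a nonzero $B$-system in $E_N$, bounded by $K$. In the notation of step $n$, let $z_w\in Z_M$ be the support of $b_w$. Define positive operators of norm at most $K$ by
$$P_nf=\sum_wf(z_w)\,U_\rho g_w,\qquad \overline P_n=\frac1{|F_n|}\sum_{s\in F_n}U_sP_nU_s^{-1}.$$
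For $v$ at level $n$, (3.3) shows that $\overline P_nf_v$ is within $K\delta$ of $\sum_{s,w}m_{vsw}D_{\rho s}g_w$. This sum is the contribution of the regular edges to $g_v$. Hence $\|\overline P_nf_v-g_v\|\le2K\delta$.

For every $t$ used in the choice of $F_n$, we have $\|U_t\overline P_n-\overline P_nU_t\|\le K\delta$. Since $f_o=\sum_{|i|=n}D_{t_i}f_{v(i)}$, and likewise for $g_o$, it follows that
$$\|\overline P_nf_o-g_o\|\le3K2^{-n}.$$
Put $Pf=\operatorname{nlim}\overline P_nf$. This operator is bounded and positive, and $Pf_o=g_o\ne0$. It commutes with $U_t$ for rational $t$, and hence for all $t$ by strong continuity. $\square$

## 4. The main estimate for $p>2$

Let $2<p<\infty$ and $q=p/2$. Let $\Lambda$ be either $\{1\}$ or $\mathbb N$, and put $\mathcal A=A(B)\bar\otimes B(\ell_2(\Lambda))$. Denote the matrix units of the second factor by $\mathsf e_{ll'}$. Suppose that $T:L_p(\mathcal A)\to L_p(N)$ is linear and
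$$\|x\|_p\le\|Tx\|_p\le C\|x\|_p .$$
Put $K=(2C^2)^q$.

**Proposition 4.1.** *There are $c>0$ and elements $W_l\in L_q(N)_+$, $l\in\Lambda$, such that the following hold for every finite nonempty $L\subset\Lambda$.*

1. *$\|\sum_{l\in L}W_l\|_q\le2C^2|L|^{1/q}$.*
2. *For every $n$ there are positive matrices $X_v$ over $L_q(N)$, indexed by the vertices at level $n$, such that $\|X_v\|_q^q\le K$ and*
$$\sum_{l\in L}\|\nu_{W_l}\wedge\Gamma_n\|\ge c|L|,\qquad\text{where }\Gamma_n=\sum_{|i|=n}D_{t_i}[X_{v(i)}]. \tag{4.1}$$

The essential point is that the $W_l$ do not depend on $n$.

### An additive square function

Let $G_n$ be the finite group of signed permutation matrices in $A_n\otimes B(\ell_2(\Lambda\cap[1,n]))$, extended by the identity to unitaries of $\mathcal A$. These groups increase with $n$. Let $G$ be their union.

Put $Q(y)=y^*y+yy^*$. Since $L_q(N)$ is reflexive, we can define
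$$\Phi(x)=\operatorname*{weak\text{-}lim}_{n\to\mathcal U}\ \frac1{|G_n|}\sum_{u\in G_n}Q(T(xu))\in L_q(N)_+ .$$
Here and below, $\varepsilon_k$ and $\varepsilon'_k$ denote independent random signs. The definition gives
$$\|\Phi(x)\|_q\le2C^2\|x\|_p^2,\qquad \Phi(xu)=\Phi(x)\quad(u\in G), \tag{4.2}$$
$$\mathbb E\,\Phi\Big(\sum_k\varepsilon_ka_kx_k\Big)=\sum_k|a_k|^2\Phi(x_k). \tag{4.3}$$

**Lemma 4.2.** *There is $c=c(p,C)>0$ with the following property. Let $(\xi_\alpha)$ be a finite family in $L_p(\mathcal A)$ isometrically equivalent to an orthonormal family. Let $a_\alpha\ge0$ satisfy $\sum a_\alpha^2=1$. Then there is a positive matrix $X$ over $L_q(N)$ such that $\|X\|_q^q\le K$ and*
$$\sum_\alpha a_\alpha^2\,\big\|[\Phi(\xi_\alpha)]\wedge[X]\big\|\ge c .$$

*Proof.* Fix $\eta>0$. The tuple $(\Phi(\xi_\alpha))_\alpha$ lies in the weakly closed convex hull of the tuples $(Q(T(\xi_\alpha u)))_\alpha$, $u\in G$. By Mazur's theorem it lies in their norm closed convex hull. Thus there are finitely many $u_\omega\in G$ and $b_\omega\ge0$, with $\sum b_\omega^2=1$, such that the elements
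$$y_{\alpha\omega}=T(\xi_\alpha u_\omega),\qquad \Phi'_\alpha=\sum_\omega b_\omega^2\,Q(y_{\alpha\omega})$$
satisfy $\|[\Phi'_\alpha]-[\Phi(\xi_\alpha)]\|\le\eta$ for all $\alpha$. Note that $\|\Phi'_\alpha\|_q^q\le K$.

For fixed signs $\varepsilon$, the element $\xi=\sum\varepsilon_\alpha a_\alpha\xi_\alpha$ has norm one. The random element $\zeta=\sum\varepsilon'_\omega b_\omega\xi u_\omega$ satisfies $\mathbb E_{\varepsilon'}\zeta\zeta^*=\xi\xi^*$. Jensen's inequality in $L_q$ gives $\mathbb E_{\varepsilon'}\|\zeta\|_p^p\ge1$. Applying $T$, we get
$$\mathbb E\Big\|\sum_{\alpha,\omega}\varepsilon_\alpha\varepsilon'_\omega a_\alpha b_\omega y_{\alpha\omega}\Big\|_p^p\ge1. \tag{4.4}$$

The noncommutative Khintchine inequality ([LP]; see [HJX] for general von Neumann algebras) states that, for a constant $\kappa=\kappa(p)$,
$$\Big(\mathbb E\big\|\sum\varepsilon_kz_k\big\|_p^p\Big)^{1/p}\le\kappa\Big(\big\|\sum \mathsf e_{k1}\otimes z_k\big\|_p+\big\|\sum \mathsf e_{1k}\otimes z_k\big\|_p\Big).$$
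Apply it first in $\alpha$ and then in $\omega$. By (4.4), one of the following four arrangements of the entries $a_\alpha b_\omega y_{\alpha\omega}$ has $L_p$-norm at least $(4\kappa^2)^{-1}$: a single column, a single row, the matrix with rows indexed by $\alpha$, or the matrix with columns indexed by $\alpha$.

Let $\mathsf R_\alpha$ and $\mathsf C_\alpha$ be the row and the column with entries $(b_\omega y_{\alpha\omega})_\omega$. The squares of the four norms equal $\|\sum a_\alpha^2X_\alpha\|_q$, where, respectively,
$$X_\alpha=\mathsf C_\alpha^*\mathsf C_\alpha,\qquad \mathsf R_\alpha\mathsf R_\alpha^*,\qquad \mathsf R_\alpha^*\mathsf R_\alpha,\qquad \mathsf C_\alpha\mathsf C_\alpha^* .$$
We have $\Phi'_\alpha=\mathsf C_\alpha^*\mathsf C_\alpha+\mathsf R_\alpha\mathsf R_\alpha^*$, and $[y^*y]=[yy^*]$ for every matrix $y$. So in all four cases
$$[X_\alpha]\le[\Phi'_\alpha].$$

Choose a case in which $X=\sum a_\alpha^2X_\alpha$ satisfies $\|X\|_q\ge(4\kappa^2)^{-2}$. Then $\|X_\alpha\|_q^q\le K$ and $\|X\|_q^q\le K$. Lemma 2.2 and concavity give
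$$(4\kappa^2)^{-2q}\le\operatorname{tr}X^q=\sum_\alpha a_\alpha^2\operatorname{tr}(X^{q-1}X_\alpha)
\le2K^{1-\beta}\Big(\sum_\alpha a_\alpha^2\|[X_\alpha]\wedge[X]\|\Big)^\beta .$$
Hence $\sum a_\alpha^2\|[\Phi'_\alpha]\wedge[X]\|\ge2c$, where $c>0$ depends only on $p$ and $C$. Taking $\eta=c$ finishes the proof. $\square$

*Proof of Proposition 4.1.* Put $W_l=\Phi(h\otimes\mathsf e_{ll})$ and $\Phi_{l,i}=\Phi(x_{ii}\otimes\mathsf e_{ll})$. Any change of signs of the terms in either of the sums
$$\sum_{l\in L}h\otimes\mathsf e_{ll},\qquad \sum_{|i|=n}t_i^{1/p}x_{ii}\otimes\mathsf e_{ll}$$
is implemented by right multiplication by an element of $G$. Thus (3.1), (4.2) and (4.3) give
$$\sum_{l\in L}W_l=\Phi\Big(\sum_{l\in L}h\otimes\mathsf e_{ll}\Big),\qquad W_l=\sum_{|i|=n}t_i^{1/q}\Phi_{l,i}.$$
The first identity proves (1). The second, together with Lemma 2.1, gives
$$\sum_{|i|=n}D_{t_i}[\Phi_{l,i}]\le\nu_{W_l}. \tag{4.5}$$

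Fix a vertex $v$ at level $n$ and a path $j$ ending at $v$. The elements
$$\xi_{l,i}=x_{ij}\otimes\mathsf e_{l1}\qquad(l\in L,\ v(i)=v)$$
are isometrically equivalent to an orthonormal family, as in (3.1). Each is obtained from $x_{ii}\otimes\mathsf e_{ll}$ by right multiplication by a permutation in $G$. Hence $\Phi(\xi_{l,i})=\Phi_{l,i}$.

Apply Lemma 4.2 with $a_{l,i}^2$ proportional to $t_i$. It gives $X_v$ such that
$$\sum_{l\in L}\ \sum_{v(i)=v}t_i\,\big\|[\Phi_{l,i}]\wedge[X_v]\big\|\ge c|L|\sum_{v(i)=v}t_i . \tag{4.6}$$
By (4.5) and the definition of $\Gamma_n$,
$$\nu_{W_l}\wedge\Gamma_n\ge\sum_{|i|=n}D_{t_i}\big([\Phi_{l,i}]\wedge[X_{v(i)}]\big).$$
Take norms, sum over $l\in L$, and use (4.6) for each $v$. This proves (4.1). $\square$

## 5. From an embedding to a $B$-system

**Proposition 5.1.** *Let $0<p<\infty$, $p\ne2$. If $L_p(A(B))\hookrightarrow L_p(N)$, then $E_N$ contains a nonzero $B$-system.*

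*Proof.* For $p>2$, apply Proposition 4.1 with $\Lambda=\{1\}$, and then Lemma 3.2 with $\gamma_v=[X_v]$ and $\nu=\nu_{W_1}$.

Now let $p<2$, and normalize the embedding $T$ as in Section 4. For $y\in L_p(N)$ put
$$\langle y\rangle=(2-p)\int_0^1\lambda\,[y/\lambda]\,d\lambda .$$
Equivalently, $\langle y\rangle(z)=(1-\frac p2)\,\tau_z(\min(|y|^2,1))$. We have $\|\langle y\rangle\|=\|y\|_p^p$ and $\langle t^{1/p}y\rangle=D_t\langle y\rangle$. Moreover,
$$\tfrac12\bigvee_k\langle y_k\rangle\le\mathbb E\Big\langle\sum_k\varepsilon_ky_k\Big\rangle\le\sum_k\langle y_k\rangle. \tag{5.1}$$
For the left inequality, write $\varepsilon_ky_k$ as half the difference of two sign sums that differ only in the $k$-th sign. For the right inequality, put $y_k'=y_k1_{[0,1]}(|y_k|)$. The right support of $\sum\varepsilon_k(y_k-y_k')$ has $\tau_z$-trace at most $\sum[y_k](z)$. Therefore
$$\tau_z\Big(\min\big(\big|\textstyle\sum\varepsilon_ky_k\big|^2,1\big)\Big)\le\sum_k[y_k](z)+\tau_z\Big(\big|\textstyle\sum\varepsilon_ky_k'\big|^2\Big).$$
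Taking expectations proves (5.1).

Call a family in $E_N^+$ *controlled* if the supremum of any $m$ of its members has norm at most $2C^pm^{p/2}$. For a controlled family there is $\gamma\in E_N^+$, with norm bounded in terms of $p$ and $C$, such that
$$\|(f-\gamma)_+\|\le\tfrac14\quad\text{for every member }f. \tag{5.2}$$
To find it, successively choose members that increase the norm of the current supremum by more than $1/4$. After $m$ steps we have $m/4\le2C^pm^{p/2}$, so the process stops after a bounded number of steps. Let $\gamma$ be the final supremum.

For unitaries $u_1,\dots,u_m\in A$, Hölder's inequality gives, as in [RX, Lemma 5.2],
$$\mathbb E\Big\|\sum\varepsilon_khu_k\Big\|_p^p\le\mathbb E\Big\|\sum\varepsilon_kd^{1/2}u_k\Big\|_2^p\le m^{p/2}.$$
By (5.1), the family of all $\langle T(hu)\rangle$, with $u$ unitary, is controlled. Choose $\nu$ satisfying (5.2) for this family.

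Let $\operatorname{av}_u$ denote the average over the signed permutation matrices $u\in A_n$. For $|i|=n$, the element $f_i=\operatorname{av}_u\langle T(x_{ij}u)\rangle$ does not depend on the path $j$ ending at $v(i)$. By (3.1) and (5.1), the family $(f_i)_{v(i)=v}$ is controlled. Choose $\gamma_v$ satisfying (5.2) for it, and define $\Gamma_n$ as in Lemma 3.2.

Put $\eta_n=\operatorname{av}_u\langle T(hu)\rangle$. The average is invariant under left multiplication of $u$ by diagonal sign matrices, so (3.1) and (5.1) give $\eta_n\le\sum_iD_{t_i}f_i$. Hence
$$\|\eta_n\|\ge1,\qquad\|(\eta_n-\nu)_+\|\le\tfrac14,\qquad\|(\eta_n-\Gamma_n)_+\|\le\tfrac14 .$$
Thus $\|\nu\wedge\Gamma_n\|\ge\frac12$, and Lemma 3.2 applies. $\square$

## 6. Proofs of the theorems

### Proof of Theorem A

A semifinite algebra $M$ satisfies $M\preceq N$ for every $N\ne0$. Indeed, $Z_M$ contains $L_\infty(\mathbb R)$ unitally, with the translation flow. Any normal state $g$ on $Z_N$ then gives the required map $z\mapsto(s\mapsto g(\theta_sz))$. Splitting off the semifinite summand, we may assume that $M$ is of type III.

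Let $z$ be a nonzero central projection of $M$, and let $B$ be the diagram given by Lemma 3.3 for $zM$. By Lemma 3.1,
$$L_p(A(B))\hookrightarrow L_p(zM)\hookrightarrow L_p(N).$$
Proposition 5.1 and Lemma 3.3 give a nonzero positive equivariant operator $P:E_{zM}\to E_N$.

The element $k=P^*1\in Z_{zM}$ is positive, nonzero and fixed by $\theta$. It therefore belongs to the centre of $zM$. Choose $\delta>0$ such that $z'=1_{[\delta,\infty)}(k)\neq0$. Then $f\mapsto P(k^{-1}z'f)$ is an equivariant Markov operator on $E_{z'M}$.

Thus every nonzero central projection dominates a nonzero central projection $z'$ with $z'M\preceq N$. A maximal orthogonal family of such projections has sum $1$. Adding the corresponding Markov operators gives $M\preceq N$. $\square$

### Proof of Theorem B

**Part 1.** By Theorem A there is a normal unital positive equivariant map $\Psi:Z_N\to Z_M$. Since $N$ is semifinite, $Z_N$ contains a projection $e_0$ such that $\theta_s(e_0)$ decreases from $1$ to $0$ as $s$ runs through $\mathbb R$.

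The projection $e_1=1_{(1/2,\infty)}(\Psi(e_0))$ has the same property. Its translates decrease because $Z_M$ is abelian. The two limits follow from $e_1\le2\Psi(e_0)$ and $1-e_1\le2\Psi(1-e_0)$.

Consequently $k=\int_{\mathbb R}e^s\theta_s(e_1)\,ds$ is a nonsingular positive self-adjoint operator affiliated with $Z_M$, and $\theta_s(k)=e^{-s}k$. Let $\lambda(t)\in\widetilde M$ be the canonical unitaries implementing the modular group, so that $\theta_s(\lambda(t))=e^{-ist}\lambda(t)$. The unitary group $k^{-it}\lambda(t)$ is fixed by $\theta$, and hence lies in $M$. It implements the modular group, so $M$ is semifinite.

**Three observations about semifinite targets.** If $N$ has a faithful normal semifinite trace $\tau_0$, identify $\widetilde N$ with $N\bar\otimes L_\infty((0,\infty),d\lambda)$. An element $X\in L_q(N,\tau_0)_+$ corresponds to $X\otimes\lambda^{-1/q}$, and
$$[X](z)=\int_0^\infty\tau_0\big(z_\lambda\,1_{(\lambda,\infty)}(X^q)\big)\,d\lambda . \tag{6.1}$$
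For matrices, replace $\tau_0$ by $\operatorname{Tr}\otimes\tau_0$. We use the notation of Proposition 4.1, and note that $\|\Gamma_n\|\le K$.

(a) *Suppose that $N$ is of type I and that $B$ has one vertex per level, with two edges of weight $1/2$, so that $A(B)=R$. Then $\|\nu\wedge\Gamma_n\|\to0$ for every $\nu\in E_N^+$.*

Write the centre of $N$ as $L_\infty(\Omega,\mu)$, and use the trace $\mu\otimes\operatorname{Tr}$ on each homogeneous summand. By (6.1), every $[X]$ has an integer-valued density with respect to $\mu\otimes d\lambda$. So the density of $\Gamma_n=2^n[2^{-n/q}X_v]$ takes values in $2^n\mathbb Z_{\ge0}$. Its support has measure at most $K2^{-n}$, and the claim follows because $\nu$ is integrable.

(b) *Suppose that $N=B(\ell_2)$ and that $B$ is the binary tree with weights $1/2$, so that $A(B)=L_\infty(0,1)$. Then again $\|\nu\wedge\Gamma_n\|\to0$ for every $\nu\in E_N^+$.*

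Here $\|X_v^q\|_\infty\le K$ and $t_i=2^{-n}$. By (6.1), $\Gamma_n$ is supported in $(0,K2^{-n}]$, which proves the claim.

(c) *Suppose that $\tau_0$ is a state and $\Lambda=\mathbb N$. Then there is an infinite set $L_0\subset\mathbb N$ such that*
$$\sum_{l\in L_0}\|\nu_{W_l}\wedge\Gamma\|\le\|\Gamma\|+1\qquad\text{for all }\Gamma\in E_N^+ .$$

Proposition 4.1(1) gives $\sum_{l\in L}\tau_0(W_l)\le2C^2|L|^{1/q}$ for all finite $L$. Since $q>1$, it follows that $\tau_0(W_l)\to0$. For every $b<\infty$ we then have
$$\nu_{W_l}(1_{\{\lambda\le b\}})\le2\tau_0(W_l)\int_0^b\lambda^{-1/q}\,d\lambda\longrightarrow0 .$$
We can therefore choose inductively an infinite set $L_0$ and disjoint bounded intervals $I_l$, $l\in L_0$, such that $\sum_{l\in L_0}\nu_{W_l}(1_{\{\lambda\notin I_l\}})\le1$. This proves (c).

**Part 2.** Proposition 4.1 with $\Lambda=\{1\}$ and observation (a) show that $L_p(R)\not\hookrightarrow L_p(N)$. By Part 1, $M$ is semifinite. If it had a type II summand, it would have a corner of type II$_1$ with a faithful normal tracial state. That corner contains $R$, so $L_p(R)\hookrightarrow L_p(M)\hookrightarrow L_p(N)$, a contradiction.

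**Part 3.** Suppose that one of the two embeddings exists. Apply Proposition 4.1 with $\Lambda=\mathbb N$, using the diagram of (a) in the first case and that of (b) in the second. The target algebra is a direct sum $N\oplus F$, where $N=B(\ell_2)$ in the second case.

The elements $W_l$ and $X_v$ split into two components satisfying the same upper bounds, and the left side of (4.1) is the sum of the two contributions. Apply (c) to the $F$-components, and fix a finite $L\subset L_0$ with $c|L|>K+2$. The $F$-contribution is at most $K+1$ for every $n$. The $N$-contribution tends to zero as $n\to\infty$, by (a) or (b). This contradicts (4.1). $\square$

### Proof of Theorem C

The implication (2)$\Rightarrow$(1) is trivial.

**(1)$\Rightarrow$(3).** If $N$ is not semifinite, apply Theorem A. Otherwise $M$ is semifinite by Theorem B. It then suffices to show that no basic space embeds into the direct sum of the basic spaces that are not greater than or equal to it. This amounts to the following seven statements.

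| Non-embedding | Source |
|---|---|
| $K_p\not\hookrightarrow L_p$ | [Mc] |
| $L_p\not\hookrightarrow S_p$ | [AL] |
| $S_p\not\hookrightarrow L_p(R)$ | [S] |
| $L_p(K_p)\not\hookrightarrow S_p\oplus L_p$ | see below |
| $L_p(R)\not\hookrightarrow L_p(S_p)$ | Theorem B(2) |
| $L_p(S_p)\not\hookrightarrow S_p\oplus L_p(R)$ | Theorem B(3) |
| $L_p(R_{0,1})\not\hookrightarrow L_p(S_p)\oplus L_p(R)$ | Theorem B(3) |

The fourth statement follows from the classical results. Suppose that $(T_1,T_2)$ is such an embedding, and fix a summand $S_p^n$ of $K_p$. The map $f\mapsto(T_1(f\otimes\mathsf e_{ij}))_{i,j\le n}$ sends $L_p$ into a finite sum of copies of $S_p$. By [AL] it is not bounded below. So there are unit vectors $f$ for which $T_1$ has arbitrarily small norm on $f\otimes S_p^n$. Then $T_2$ embeds the spaces $S_p^n$ uniformly into $L_p$, contrary to [Mc].

**(3)$\Rightarrow$(2).** In the semifinite case, the order relations between basic spaces are given by the natural complemented inclusions, and each of the thirteen spaces is isomorphic to its square [HRS]. This gives (2).

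Now suppose that $N$ has a nonzero type III summand $N_3$ and that $M\preceq N$. Write $M=M_s\oplus M_3$, with $M_s$ semifinite and $M_3$ of type III or zero. The first paragraph of the proof of Theorem A shows that $N\preceq N_3$. Hence $M_3\preceq N_3$ if $M_3\neq0$, and [GHZ, Theorem 1.1] embeds $L_p(M_3)$ complementably into $L_p(N_3)$.

The space $L_p(M_s)$ embeds complementably into $L_p(R_{0,1})$, which embeds complementably into $L_p(N_3)$; see [HuS, §1]. Finally, $N_3\cong M_2(N_3)$, so $L_p(N_3)\oplus L_p(N_3)$ embeds complementably into $L_p(N_3)$. This proves (2). $\square$
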